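\documentclass{amsproc}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}^-}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[A spectral large sieve for Chevalley groups]{A Spectral Large Sieve and Sarnak's Density Hypothesis for Chevalley Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

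\begin{abstract}
We prove a large sieve inequality for the Fourier coefficients of Maass cusp forms on any simple Chevalley group, in spectral windows of any size. For $\SL_n(\Z)$ we obtain Sarnak's density hypothesis in the spectral aspect, for all $n$ and at all places. For the other groups we obtain it at the finite places, with harmonic weights. The proof rests on the fact that the leading term at infinity of a Bessel coefficient is the same for all representations in a window.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the group of real points of a simply connected Chevalley group with irreducible root system $\Phi$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $\rho$ the half sum of the positive roots, and $d=|\Phi^+|$. Let $G=NAK$ be the Iwasawa decomposition attached to a Chevalley system $x_\alpha(t)$, so that $\dim G/K=d+r$. Let $B^-=N^-Z_K(A)A$ be the opposite Borel subgroup. We give $N(\Z)\backslash N$ volume $1$, and fix a Haar measure on $G$ and a Weyl invariant Euclidean norm on $\fa^*$.

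Let $\chi:N\to\R$ be the homomorphism with $\chi(x_{\alpha_i}(t))=2\pi t$ that is trivial on the other root groups. For $y\in\R_{>0}^r$ define $a_y\in A$ by $a_y^{\alpha_i}=y_i$, and put
\[
\psi_y(x)=\exp\big(i\chi(a_yxa_y^{-1})\big),\qquad x\in N.
\]
A scalar $T$ in place of $y$ stands for $(T,\dots,T)$. Thus $\psi_T=e^{iT\chi}$.

For $\lambda\in\fa_\C^*$, let $\pi_\lambda$ be the action of $G$ by right translation on the space $I(\lambda)$ of smooth functions with $\varphi(bag)=a^{-\lambda-\rho}\varphi(g)$ for $b\in N^-Z_K(A)$ and $a\in A$. Let $\varphi_\lambda\in I(\lambda)$ be equal to $1$ on $K$. The Jacquet integral
\[
\ell_{\lambda,y}(\varphi)=\int_N\varphi(x)\ov{\psi_y(x)}\,dx
\]
converges when $\Re\lambda$ is strictly dominant, and continues holomorphically to all $\lambda$ \cite{Jac}, \cite[\S15.4]{Wal}. With $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$, put
\[
\gamma(\lambda)=\prod_{\alpha>0}\Gamma_\R\big(1+\langle\lambda,\alpha^\vee\rangle\big),\qquad
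W_\lambda(g)=\gamma(\lambda)\,\ell_{\lambda,1}(\pi_\lambda(g)\varphi_\lambda).
\]
By \cite{Jac}, $W_\lambda$ is entire and Weyl invariant in $\lambda$.

Let $\Gamma$ be a subgroup of finite index in $G(\Z)$ containing $N(\Z)$. Let $\cB$ be an orthonormal basis of Maass cusp forms on $\Gamma\backslash G/K$, and let $\lambda_u$ be the spectral parameter of $u\in\cB$. For $m\in\Z_{>0}^r$ the \emph{Fourier coefficient} $A_u(m)$ is defined by
\begin{equation}\label{eq:Fourier}
\int_{N(\Z)\backslash N}u(xg)\ov{\psi_m(x)}\,dx=A_u(m)\,a_m^{-\rho}\,W_{\lambda_u}(a_mg).
\end{equation}
We normalize it by
\[
b_u(m)=|\gamma(\lambda_u)\gamma(-\lambda_u)|^{1/2}A_u(m).
\]
Both are understood to be zero when the left side of \eqref{eq:Fourier} vanishes identically. For $\SL_2$ the factor $\gamma(\lambda_u)\gamma(-\lambda_u)$ is Kuznetsov's $1/\cosh(\pi t_u)$.

For $\mu\in\fa^*$, let $\cB(\mu,M)$ be the set of $u\in\cB$ such that $|\Im\lambda-\mu|\leqslant M$ for some Weyl conjugate $\lambda$ of $\lambda_u$. In the statements below,
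\[
1\leqslant M\leqslant T,\qquad |\mu|\leqslant T,\qquad V=T^dM^r.
\]
The Plancherel measure of the window is of order $V$ if $M\asymp T$, or if $\mu$ has distance $\gg T$ from the walls.

\begin{thm}\label{thm:main}
For all complex numbers $c_m$ supported on $a_m^{2\rho}\leqslant V$,
\begin{equation}\label{eq:sieve}
\sum_{u\in\cB(\mu,M)}\Big|\sum_mc_mb_u(m)\Big|^2\ll_\eps VT^\eps\sum_m|c_m|^2.
\end{equation}
\end{thm}

For $\SL_n$ we have $r=n-1$ and $d=n(n-1)/2$, and there is a second admissible range. Put $|m|=m_1m_2^2\cdots m_{n-1}^{n-1}$. Let $\Gamma_0(q)\subset\SL_n(\Z)$ consist of the matrices with last row $\equiv(0,\dots,0,*)$ modulo $q$.

\begin{thm}\label{thm:SLn}
For $G=\SL_n(\R)$ and $\Gamma=\Gamma_0(q)$, the inequality \eqref{eq:sieve} holds for all $c_m$ supported on $|m|\leqslant qT^{n-1}M$.
\end{thm}

In the remaining statements $\Gamma=G(\Z)$, and $\cB$ consists of Hecke eigenforms. Let $t_p(u)$ be the Satake parameter of $u$ at a prime $p$, and let
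\[
\sigma_p(u)=\max_{\nu,w}\frac{\log_p|t_p(u)^{w\nu}|}{\langle\rho,\nu\rangle},
\]
where $w$ runs over the Weyl group and $\nu$ over the nonzero dominant elements of the coroot lattice. This number is $0$ if $u$ is tempered at $p$, and it would be $1$ for the constant function. Sarnak's density hypothesis \cite{Sar,SX} predicts that a family of size $V$ has $O(V^{1-\sigma+\eps})$ members with $\sigma_p\geqslant\sigma$.

For $\SL_n$ we take eigenforms of all the Hecke operators of $\GL_n$. Then $b_u(m)=b_u(1)h_u(m)$, where $h_u$ is multiplicative and is given on prime powers by Schur polynomials in the Satake parameters. The Rankin--Selberg method, Stade's formula \cite{Sta} and Li's bound \cite{Li} give
\begin{equation}\label{eq:weight}
|b_u(1)|^2\asymp\Big(\mathop{\mathrm{Res}}_{s=1}L(s,u\times\tilde u)\Big)^{-1}\gg_\eps(1+|\lambda_u|)^{-\eps}.
\end{equation}
Let $p^{\theta_p(u)}$ be the largest modulus of the $n$ Satake parameters at $p$. Let $\theta_\infty(u)$ be the largest real part of the $n$ coordinates of $\lambda_u$.

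\begin{cor}\label{cor:density}
For every prime $p$ and every $\sigma\geqslant0$,
\begin{equation}\label{eq:density}
\sum_{u\in\cB(\mu,M),\ \sigma_p(u)\geqslant\sigma}|b_u(1)|^2\ll_{p,\eps}V^{1-\sigma}T^\eps.
\end{equation}
For $\SL_n$ the weight $|b_u(1)|^2$ may be omitted, and for $\theta\geqslant0$ we also have
\begin{equation}\label{eq:densityn}
\#\{u\in\cB(\mu,M):\theta_p(u)\geqslant\theta\}\ll_{p,\eps}V\,(T^{n-1}M)^{-2\theta}\,T^\eps.
\end{equation}
\end{cor}

\begin{thm}\label{thm:real}
For $\SL_n(\Z)$ and $\theta>0$,
\[
\#\{u\in\cB(0,T):\theta_\infty(u)\geqslant\theta\}\ll_\eps T^{d+r-1-2(n-1)\theta+\eps}.
\]
\end{thm}

Since $\theta_\infty(u)<1/2$, it follows that at every place $v$
\[
\#\{u\in\cB(0,T):\theta_v(u)\geqslant\theta\}\ll_{v,\eps}T^{d+r-2n\theta+\eps}.
\]
The density hypothesis in this form asks for the exponent $d+r-(n+2)\theta$. So it holds for all $n$, with a power to spare when $n\geqslant3$ and $\theta>0$.

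\begin{cor}\label{cor:moments}
For $\SL_n(\Z)$ with $n\geqslant3$,
\begin{gather}
\sum_{u\in\cB(0,T)}|h_u(m)|^2\ll_\eps\big(T+|m|^{1/n}\big)^{d+r+\eps},\label{eq:Hecke}\\
\sum_{u\in\cB(\mu,M)}|L(\tfrac12,u)|^2\ll_\eps VT^\eps,\qquad
\sum_{u\in\cB(0,T)}|L(\tfrac12,u)|^4\ll_\eps T^{d+r+\eps}.\label{eq:moments}
\end{gather}
\end{cor}

\subsection*{Remarks}

For $\SL_2$ these large sieve inequalities go back to Deshouillers and Iwaniec \cite{DI}; see Jutila \cite{Jut} for short windows. For $\SL_3$, density theorems and large sieve inequalities are due to Blomer \cite{Blo1}, Blomer, Buttcane and Raulf \cite{BBR}, Young \cite{You}, and Blomer and Buttcane \cite{BB}. The range $T^3$ given by Theorem \ref{thm:SLn} for $n=3$ and $M=T$ agrees with \cite{BB}. These proofs use detailed information on Bessel kernels and Kloosterman sums. For both topics in higher rank, see \cite{But} and \cite{CCLY}.

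For general $n$, Matz and Templier \cite{MT} proved a bound $T^{d+r-c\theta}$ with a small $c>0$. The density hypothesis was proved in the level aspect by Blomer \cite{Blo2}, Assing and Blomer \cite{AB}, and Assing, Blomer and Nelson \cite{ABN}. For bounded $T$, Theorem \ref{thm:SLn} is essentially the large sieve of \cite{Blo2}. Jana \cite{Jan} proved the hypothesis for the much larger family cut out by a bound on the analytic conductor. To our knowledge, the spectral aspect was open for $n\geqslant4$. Jana and Kamber \cite{JK} assume it in the form
\[
\sum_{u\in\cB(0,T)}|h_u(p^l,1,\dots,1)|^2\ll_{p,\eps}(Tp^l)^\eps\big(T^{d+r}+p^{l(n-1)}\big),
\]
and deduce that the Diophantine exponent of $\SL_n(\Z[1/p])$ on $G/K$ has the optimal value $1$. As $(d+r)/n\leqslant n-1$, their assumption follows from \eqref{eq:Hecke}.

One step of our argument resembles the proof of the Whittaker--Plancherel formula for $\SL_2(\C)$ by Qi and Yang \cite{QY}, which follows Baruch and Mao \cite{BM}. There the Whittaker coefficient of a test function is recovered from a limit at infinity. This works because the leading term of the Bessel function at infinity does not depend on the representation, and because partial integration provides the majorant for dominated convergence. Theorem \ref{thm:asymptotic} below is an analogue of this principle for all Chevalley groups, in which the representation may move together with the point at infinity. It says that a test function placed at height $T^{1+\eps}$ detects all the representations in a window with comparable weights. Globally, such a test function lies so high in the cusp that no Kloosterman term occurs.

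Several ideas are borrowed. Removing the Kloosterman terms by a support condition is the method of \cite{Blo2} and \cite{Jan}. Our test functions are real analogues of the conjugated congruence subgroups of \cite{AB,ABN}, and they are localized in the sense of Nelson and Venkatesh \cite{NV}. The use of Poincar\'e series without a $K$-type goes back to Cogdell and Piatetski-Shapiro \cite{CPS}. Lemma \ref{lem:truncation} is a real form of the stabilization of $p$-adic Jacquet integrals \cite{CS}.

We do not remove the weights in \eqref{eq:density} for groups other than $\SL_n$. They vanish on non-generic forms, and otherwise they are the subject of the conjecture of Lapid and Mao \cite{LM}. We treat exceptional parameters at the real place only for $\SL_n$. Near the walls, $V$ may exceed the Plancherel measure of the window.

\subsection*{Assumption}

From now on we discard the forms $u$ all of whose coefficients $A_u(m)$ vanish. Implied constants may depend on $G$, on the fixed cutoff functions, and on auxiliary exponents such as $\eps$, $\delta$ and $k$. They never depend on $\Gamma$, $T$, $M$, $\mu$ or $u$.

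\section{Poincar\'e series and Bessel coefficients}

\subsection{Principal series}

For $\varphi\in I(\lambda)$ let $\|\varphi\|$ be its norm in $L^2(K)$. The integral $\int_N\varphi\varphi'\,dx$ is an invariant pairing of $I(\lambda)$ with $I(-\lambda)$, and it is a fixed multiple of $\int_K\varphi\varphi'\,dk$. A change of variables gives
\begin{equation}\label{eq:scaling}
\ell_{\lambda,1}(\pi_\lambda(a_y)\varphi)=a_y^{\rho-\lambda}\,\ell_{\lambda,y}(\varphi).
\end{equation}

Each $u\in\cB$ generates an irreducible subrepresentation $\pi_u$ of $L^2(\Gamma\backslash G)$, and these are mutually orthogonal. Let $\lambda$ be any Weyl conjugate of $\lambda_u$. By unitarity, $|\Re\lambda|\leqslant|\rho|$ and $-\bar\lambda$ is conjugate to $\lambda$. By our assumption $\pi_u$ is generic. A generic Langlands quotient is the full standard module \cite[Theorem 6.2]{Vog}, so $I(\lambda)$ is irreducible. Together with the uniqueness of Whittaker functionals, this justifies \eqref{eq:Fourier}. It also shows that $\gamma(\lambda)$ and $\gamma(-\bar\lambda)$ are finite, because a nonzero functional cannot vanish on all the translates of a cyclic vector.

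By the Casselman--Wallach theorem \cite[Chapter 11]{Wal} there are isomorphisms
\[
\iota:I(\lambda)\to\pi_u^\infty,\qquad\iota':I(-\bar\lambda)\to\pi_u^\infty
\]
that send the spherical vectors to $u$. The invariant pairing is unique up to a scalar, which we compute on the spherical vectors. This gives
\begin{equation}\label{eq:pairing}
\langle\iota\varphi,\iota'\varphi'\rangle=C\int_N\varphi\,\ov{\varphi'}\,dx,
\end{equation}
where $C>0$ depends only on $G$.

\subsection{Poincar\'e series}

We extend linear forms on $\fa$ to $\fb=\fa\oplus\fn^-$ by zero on $\fn^-$. Fix a nonzero $F_0\geqslant0$ in $C_c^\infty(\fb)$, supported in a ball $|Y|\leqslant c_0$, where $c_0$ is sufficiently small in terms of $G$. Put
\[
F(Y)=M^{d+r}F_0(MY)e^{-i\mu(Y)},\qquad
\pi_\lambda(F)=\int_{\fb}F(Y)\pi_\lambda(\exp(-Y))\,dY.
\]
Since $NB^-$ is open in $G$, there is a smooth function $\Psi_y$, supported in $N\exp(-\mathrm{supp}\,F)$, such that $\Psi_y(xg)=\psi_y(x)\Psi_y(g)$ and
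\[
\int_{N\backslash G}W(g)\ov{\Psi_y(g)}\,dg=\int_{\fb}F(Y)W(\exp(-Y))\,dY
\]
for every continuous $W$ with the same equivariance. Its norm in $L^2(N\backslash G)$ satisfies
\begin{equation}\label{eq:norm}
\|\Psi_y\|^2\asymp\int|F(Y)|^2\,dY\asymp M^{d+r}.
\end{equation}
Define the Poincar\'e series
\[
P_{m,y}(g)=(a_ya_m^{-1})^\rho\sum_{\tau\in N(\Z)\backslash\Gamma}\Psi_y(a_y^{-1}a_m\tau g).
\]
It lies in $C_c^\infty(\Gamma\backslash G)$. We unfold it, and use \eqref{eq:Fourier}, \eqref{eq:scaling} and the rule $\int_{N\backslash G}f(ag)\,dg=a^{2\rho}\int_{N\backslash G}f(g)\,dg$. The result is
\begin{equation}\label{eq:unfold}
\langle\iota\varphi,P_{m,y}\rangle=\gamma(\lambda)\,a_y^{-\lambda}A_u(m)\,\ell_{\lambda,y}(\pi_\lambda(F)\varphi).
\end{equation}
The same formula holds for $\iota'$, with $-\bar\lambda$ in place of $\lambda$.

\subsection{Bessel coefficients}

Now take $y=T$. By the equivariance of $\ell_{\lambda,T}$, we may replace $F$ in $\ell_{\lambda,T}\circ\pi_\lambda(F)$ by a function in $C_c^\infty(G)$. Hence there is a smooth vector $e_\lambda\in I(-\lambda)$ with
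\[
\ell_{\lambda,T}(\pi_\lambda(F)\varphi)=\int_N\varphi\,e_\lambda\,dx .
\]
We define the \emph{Bessel coefficient}
\[
J_\lambda=\int_Ne_\lambda\,\ov{e_{-\bar\lambda}}\,dx.
\]
This is the value of the Bessel distribution of $\pi_\lambda$ at $F*F^*$.

\begin{lem}\label{lem:projection}
Let $P=\sum_m\ov{c_m}P_{m,T}$ be a finite sum, and let $P_u$ be its orthogonal projection to $\pi_u$. Then
\[
\|P_u\|^2=C^{-1}|J_\lambda|\,\Big|\sum_mc_mb_u(m)\Big|^2.
\]
\end{lem}

\begin{proof}
The vector $P_u$ is smooth, so $P_u=\iota\varphi_1=\iota'\varphi_1'$ for some $\varphi_1$ and $\varphi_1'$. Put $S=\sum c_mA_u(m)$. Comparing \eqref{eq:pairing} with \eqref{eq:unfold}, we find
\[
C\,\ov{\varphi_1'}=\gamma(\lambda)a_T^{-\lambda}S\,e_\lambda,\qquad
C\,\ov{\varphi_1}=\gamma(-\bar\lambda)a_T^{\bar\lambda}S\,e_{-\bar\lambda}.
\]
Therefore $\|P_u\|^2=C\int_N\varphi_1\ov{\varphi_1'}\,dx=C^{-1}\gamma(\lambda)\gamma(-\lambda)|S|^2J_\lambda$. Now take absolute values.
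\end{proof}

We also write $\chi$ for the linear form on $\mathfrak g$ that is the differential of $\chi$ on $\fn$ and is zero on $\fb$. Under the Killing form it corresponds to a principal nilpotent element $f\in\fn^-$, whose centralizer in $\mathfrak g$ lies in $\fn^-$. For $X\in\fn$ we have $[f,X]\in\fa\oplus\fn$, and this space is dual to $\fb$. Consequently
\begin{equation}\label{eq:injective}
X\mapsto\chi([X,\,\cdot\,])\ \text{ is an injective map from $\fn$ to the dual of $\fb$.}
\end{equation}
For $\kappa\in\fa^*$ and $X\in\fn$ put
\[
\widehat F_0(\kappa,X)=\int_{\fb}F_0(Y)e^{i\kappa(Y)-i\chi([X,Y])}\,dY,\qquad
\cJ(\kappa)=\int_\fn|\widehat F_0(\kappa,X)|^2\,dX.
\]
By \eqref{eq:injective}, $\cJ$ is finite and continuous. It is positive for $|\kappa|\leqslant1$, since $\Re\widehat F_0(\kappa,0)>0$ when $c_0$ is small. Our main analytic result is the following.

\begin{thm}\label{thm:asymptotic}
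Fix $0<\delta<1$. Suppose that
\[
|\mu|+M\leqslant T^{1-\delta},\qquad|\Im\lambda-\mu|\leqslant M,\qquad|\Re\lambda|\leqslant|\rho|.
\]
Then, as $M\to\infty$,
\[
J_\lambda=\Big(\frac MT\Big)^d\Big(\cJ\Big(\frac{\Im\lambda-\mu}M\Big)+o(1)\Big),
\]
uniformly in $T$, $\mu$ and $\lambda$. In particular $|J_\lambda|\gg(M/T)^d$ for $M$ large.
\end{thm}

\section{Vanishing of orbital integrals}

Let $\omega_1,\dots,\omega_r$ be the fundamental weights, $w_0$ the longest Weyl element, and $\hgt$ the height function on the root lattice.

\begin{lem}\label{lem:roots}
Let $w\neq1$ be a Weyl element that sends each simple root either to a simple root or to a negative root. Then
\begin{enumerate}
\item $w\omega_i=w_0\omega_i$ for some $i$;
\item $w\omega_i\neq\omega_i$ for all $i$;
\item $\hgt(\rho-w\rho)\geqslant d$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L$ be the set of simple roots that $w$ keeps positive. It is a proper subset. Let $\Phi_L$ be the subsystem it generates, and $w_L$ the longest element of its Weyl group. If $\alpha\in L$, then $ww_L\alpha<0$. If $\alpha\notin L$ is simple, then $w\alpha$ is negative and lies outside the span of the simple roots $wL$. As $ww_L\alpha$ differs from $w\alpha$ by an element of that span, it is negative too. Hence $w=w_0w_L$, and (1) holds for every $\alpha_i\notin L$.

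The highest root $\tilde\alpha$ is not in $\Phi_L$, so $w\tilde\alpha<0$. If $w\omega_i=\omega_i$, we would get $0<\langle\omega_i,\tilde\alpha^\vee\rangle=\langle\omega_i,w\tilde\alpha^\vee\rangle\leqslant0$. This proves (2).

Finally, $\hgt(\rho-w\rho)$ is the sum of the heights of the roots in $\Phi^+\smallsetminus\Phi_L$. Starting from a simple root outside $L$, we can reach $\tilde\alpha$ through positive roots by adding one simple root at a time. This gives roots in $\Phi^+\smallsetminus\Phi_L$ of heights $1,2,\dots,h-1$, where $h$ is the Coxeter number. Since $h-1\geqslant r$, the sum is at least $h(h-1)/2\geqslant hr/2=d$.
\end{proof}

In the next theorem, $mz$ denotes the coordinatewise product.

\begin{thm}\label{thm:orthogonal}
There is a constant $c>0$, depending only on $G$, with the following property. Let $T,M\geqslant1$, let $z\in[1,\infty)^r$, and put $y=(T/z_1,\dots,T/z_r)$. Suppose that one of the following holds:
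\begin{enumerate}
\item $a_{mz}^{2\rho}$ and $a_{m'z}^{2\rho}$ are at most $c\,T^dM^r$;
\item $G=\SL_n(\R)$, $\Gamma=\Gamma_0(q)$, and $|mz|$ and $|m'z|$ are at most $c\,qT^{n-1}M$.
\end{enumerate}
Then $\langle P_{m,y},P_{m',y}\rangle=\delta_{m,m'}\|\Psi_y\|^2$.
\end{thm}

\begin{proof}
Up to the normalizing factors, the inner product is the sum over $\tau\in N(\Z)\backslash\Gamma/N(\Z)$ of the orbital integrals
\[
O_\tau=\int_{\Gamma_\tau\backslash G}\Psi_y(a_y^{-1}a_m\tau g)\,\ov{\Psi_y(a_y^{-1}a_{m'}g)}\,dg.
\]
Here $\Gamma_\tau=N(\Z)\cap\tau^{-1}N(\Z)\tau$, which is a lattice in $N_\tau=N\cap\tau^{-1}N\tau$. Suppose that $O_\tau\neq0$. Write $\tau=x_1t\dot wx_2$ according to the Bruhat decomposition, with $x_1,x_2\in N$, $t\in Z_K(A)A$ and $\dot w\in G(\Z)$.

Integrating first over $\Gamma_\tau\backslash N_\tau$, we see that $\psi_m(\tau x\tau^{-1})=\psi_{m'}(x)$ for all $x\in N_\tau$. Let $\alpha$ be simple with $w\alpha>0$, and take $x=x_2^{-1}x_\alpha(s)x_2$. The right side is then a nontrivial character of $s$, which forces $w\alpha$ to be simple. So either $w=1$ or Lemma \ref{lem:roots} applies.

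The support of $\Psi_y$ shows that $N\tau N$ contains an element
\[
g_0=a_{mz}^{-1}a_T\,b\,a_T^{-1}a_{m'z},
\]
where $b\in N^-A$ is at distance $O(1/M)$ from $1$. If $w=1$, then $g_0\in tN\cap N^-A$. Thus $t\in A\cap G(\Z)=\{1\}$ and $\tau\in N(\Z)$. This double coset contributes $\delta_{m,m'}\|\Psi_y\|^2$.

Now let $w\neq1$. In the representation of highest weight $\omega_i$, choose a $G(\Z)$-stable lattice that is the sum of its weight components, and a generator $v_i$ of its highest component. Let $\Delta_i(g)$ be the coefficient of $\dot wv_i$ in $gv_i$. On $N\tau N$ this function has the constant value $t^{w\omega_i}$, and $\Delta_i(\tau)$ is an integer. By Lemma \ref{lem:roots}(2) we have $\Delta_i(1)=0$, so $\Delta_i(b)\ll1/M$. Evaluating $\Delta_i$ at $g_0$ gives
\begin{equation}\label{eq:minor}
1\leqslant|\Delta_i(\tau)|\ll M^{-1}\,T^{-\hgt(\omega_i-w\omega_i)}\,a_{mz}^{-w\omega_i}\,a_{m'z}^{\omega_i}.
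\end{equation}

In case (1), multiply \eqref{eq:minor} over all $i$. As $\rho+w\rho$ is a sum of positive roots, $a_{mz}^{-w\rho}\leqslant a_{mz}^\rho$. By Lemma \ref{lem:roots}(3),
\[
1\ll M^{-r}T^{-d}a_{mz}^\rho a_{m'z}^\rho\leqslant c.
\]
This is impossible for small $c$.

In case (2), take $i$ as in Lemma \ref{lem:roots}(1). Up to sign, $\Delta_i(\tau)$ is the minor of $\tau$ formed from the last $i$ rows and the first $i$ columns, so it is divisible by $q$. Moreover $\hgt(\omega_i-w_0\omega_i)=i(n-i)\geqslant n-1$. The matrix $|mz|^{1/n}a_{mz}$ has diagonal entries at least $1$, with product $|mz|$, and likewise for $m'z$. Hence $a_{mz}^{-w_0\omega_i}\leqslant|mz|^{i/n}$ and $a_{m'z}^{\omega_i}\leqslant|m'z|^{1-i/n}$. Now \eqref{eq:minor} gives $q\ll cq$, which is again impossible for small $c$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:SLn}}

We grant Theorem \ref{thm:asymptotic} for the moment; its proof occupies \S\ref{sec:Jacquet} and \S\ref{sec:completion}.

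Let $\eps>0$ be small and let $C_0$ be large in terms of $\eps$. Form the Poincar\'e series with the parameters
\[
T_1=(C_0T)^{1+2\eps},\qquad M_1=M(C_0T)^\eps
\]
in place of $T$ and $M$, and put $P=\sum\ov{c_m}P_{m,T_1}$. Theorem \ref{thm:orthogonal}, with $z=1$, applies to any two indices in the support of $c_m$. By \eqref{eq:norm},
\[
\|P\|^2\ll M_1^{d+r}\sum_m|c_m|^2.
\]
For $u\in\cB(\mu,M)$ choose $\lambda$ with $|\Im\lambda-\mu|\leqslant M$. The hypotheses of Theorem \ref{thm:asymptotic} hold for $T_1$ and $M_1$ with $\delta=\eps/2$, and $M_1\geqslant C_0^\eps$ is large. So Lemma \ref{lem:projection} gives
\[
\|P_u\|^2\gg(M_1/T_1)^d\Big|\sum_mc_mb_u(m)\Big|^2.
\]
By Bessel's inequality $\sum_u\|P_u\|^2\leqslant\|P\|^2$, we obtain \eqref{eq:sieve} with the factor $T_1^dM_1^r\ll VT^{O(\eps)}$. \qed

\section{Estimates for the Jacquet integral}\label{sec:Jacquet}

In this section $\Re\lambda$ stays in a fixed compact set. Fix a basis of $\fb$ consisting of elements of $\fa$ and root vectors. For $\varphi\in I(\lambda)$ and $k\geqslant0$ put
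\[
\|\varphi\|_k=\max_{j\leqslant k}\ \max_{Z_1,\dots,Z_j}\ (1+|\lambda|)^{k-j}\,\|\pi_\lambda(Z_1\cdots Z_j)\varphi\|,
\]
where the $Z_i$ run over this basis. Only derivatives along $B^-$ enter these norms.

\begin{lem}\label{lem:parts}
Let $\zeta\in C_c^\infty(N\smallsetminus\{1\})$. For all $T>0$ and $k\geqslant0$,
\[
\int_N\zeta\,\varphi\,\ov{\psi_T}\,dx\ll_{\zeta,k}T^{-k}\|\varphi\|_k.
\]
\end{lem}

\begin{proof}
For $Z\in\fb$, decompose $\Ad(x)Z$ along $\mathfrak g=\fn^-\oplus\fa\oplus\fn$. Let $H_Z(x)$ be the component in $\fa$. The component in $\fn$, translated on the right by $x$, defines a vector field $D_Z$ on $N$. On $N$ we then have
\[
D_Z\varphi=\pi_\lambda(Z)\varphi+(\lambda+\rho)(H_Z)\,\varphi,\qquad
D_Z\ov{\psi_T}=-iTQ_Z\ov{\psi_T},
\]
where $Q_Z(x)=\chi(\Ad(x)Z)$.

Suppose that $Q_Z(x)=0$ for all $Z\in\fb$. The element $\Ad(x^{-1})f-f$ of $\fa\oplus\fn$ is then orthogonal to $\fb$, so it is zero. Hence $\log x$ centralizes $f$, and $x=1$. We may therefore write $\zeta=\sum_ZQ_Z\zeta_Z$, where $Z$ runs over the basis and $\zeta_Z=\zeta Q_Z/\sum_{Z'}Q_{Z'}^2$ is smooth. Partial integration yields
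\[
\int_N\zeta\varphi\ov{\psi_T}\,dx=-\frac iT\sum_Z\int_N\big(\zeta_ZD_Z\varphi+\mathrm{div}(\zeta_ZD_Z)\varphi\big)\ov{\psi_T}\,dx.
\]
The right side is a combination of integrals of the original kind, with cutoffs independent of $\lambda$. Each of them either involves some $\pi_\lambda(Z)\varphi$ and has coefficient $O(1/T)$, or involves $\varphi$ and has coefficient $O((1+|\lambda|)/T)$. We repeat this $k$ times and finish with the Cauchy--Schwarz inequality.
\end{proof}

Fix $\eta\in C_c^\infty(N)$ equal to $1$ near the identity.

\begin{lem}\label{lem:truncation}
For $T\geqslant1$ and all sufficiently large $k$,
\[
\ell_{\lambda,T}(\varphi)=\int_N\eta\,\varphi\,\ov{\psi_T}\,dx+O\big(T^{-k}\|\varphi\|_k\big).
\]
\end{lem}

\begin{proof}
For $s\geqslant1$ put
\[
\mathcal I(s)=\int_N\eta(a_s^{-1}xa_s)\varphi(x)\ov{\psi_T(x)}\,dx.
\]
Let $\zeta(x)$ be the derivative of $\eta(a_s^{-1}xa_s)$ at $s=1$. It vanishes near the identity. The substitution $x\mapsto a_sxa_s^{-1}$ gives
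\[
s\,\mathcal I'(s)=a_s^{\rho-\lambda}\int_N\zeta\cdot\big(\pi_\lambda(a_s^{-1})\varphi\big)\cdot\ov{\psi_{sT}}\,dx.
\]
The operator $\Ad(a_s)$ multiplies each basis element of $\fb$ by a number in $(0,1]$. The operator $\pi_\lambda(a_s^{-1})$ has norm $O(s^{C_1})$ on $L^2(K)$ for some $C_1$. Hence $\|\pi_\lambda(a_s^{-1})\varphi\|_k\ll s^{C_1}\|\varphi\|_k$. By Lemma \ref{lem:parts},
\[
s\,\mathcal I'(s)\ll s^{C_2}(sT)^{-k}\|\varphi\|_k,
\]
with $C_2$ independent of $k$. For $k>C_2$ it follows that $\mathcal I(\infty)$ exists and differs from $\mathcal I(1)$ by $O(T^{-k}\|\varphi\|_k)$.

If $\varphi|_K$ is fixed, the convergence is locally uniform in $\lambda$, so $\mathcal I(\infty)$ is entire. It equals the Jacquet integral in the domain of absolute convergence. Hence it equals $\ell_{\lambda,T}(\varphi)$ for all $\lambda$.
\end{proof}

\section{Completion of the proof of Theorems \ref{thm:main} and \ref{thm:SLn}}\label{sec:completion}

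It remains to prove Theorem \ref{thm:asymptotic}. We keep its hypotheses, and take $\eta$ with sufficiently small support. Note that $-\bar\lambda$ satisfies the same hypotheses as $\lambda$ and has the same imaginary part.

\subsection{Truncation of the Bessel coefficient}

For $Z\in\fb$ we have $\pi_\lambda(Z)\pi_\lambda(F)=\pi_\lambda(F')$, where $F'$ comes from $F$ by a first order differential operator with smooth coefficients. The derivatives of $F$ of order $j$ have $L^1$-norm $O((M+|\mu|)^j)$. Hence
\[
\|\pi_\lambda(F)\varphi\|_k\ll T^{(1-\delta)k}\|\varphi\|.
\]
Let $\xi\in I(-\lambda)$ be supported in $B^-N$ and equal to $\eta\ov{\psi_T}$ on $N$. Put
\[
e_\lambda^0=\int_{\fb}F(Y)\pi_{-\lambda}(\exp Y)\xi\,dY.
\]
By the invariance of the pairing, the main term of Lemma \ref{lem:truncation} for $\pi_\lambda(F)\varphi$ is $\int_N\varphi e_\lambda^0\,dx$. The lemma therefore says that $\|e_\lambda-e_\lambda^0\|\ll T^{-\delta k}$. As $\|e_\lambda^0\|\ll1$, we get
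\begin{equation}\label{eq:J0}
J_\lambda=\int_Ne_\lambda^0\,\ov{e_{-\bar\lambda}^0}\,dx+O(T^{-d-1}).
\end{equation}

The function $e_\lambda^0$ is supported in $B^-U$, where $U$ is a small neighborhood of $1$ in $N$. For $x\in U$ and small $Y\in\fb$ write
\[
x\exp Y\in N^-\exp(H(x,Y))\,x_Y,\qquad H(x,Y)\in\fa,\quad x_Y\in N.
\]
Then
\begin{equation}\label{eq:e0}
e_\lambda^0(x)=\int_{\fb}F(Y)\,e^{(\lambda-\rho)(H(x,Y))}\,\eta(x_Y)\,\ov{\psi_T(x_Y)}\,dY.
\end{equation}
Let $Y_\fa$ be the component of $Y$ in $\fa$, let $|x|=|\log x|$, and put
\[
R(x,Y)=H(x,Y)-Y_\fa,\qquad S(x,Y)=\chi(x_Y)-\chi(x).
\]
These smooth functions vanish when $x=1$ and when $Y=0$. The derivative of $S(x,\cdot)$ at $Y=0$ is $Y\mapsto\chi(\Ad(x)Y)$. Thus
\begin{equation}\label{eq:Taylor}
R(x,Y)\ll|x||Y|,\qquad S(x,Y)=\chi([\log x,Y])+O\big(|x||Y|(|x|+|Y|)\big).
\end{equation}

\subsection{Passage to the limit}

Put $x=\exp(MX/T)$ and $\phi_\lambda(X)=\psi_T(x)e_\lambda^0(x)$. Replacing $Y$ by $Y/M$ in \eqref{eq:e0}, we obtain for $x\in U$
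\[
\phi_\lambda(X)=\int_{\fb}F_0(Y)\,g(X,Y)\,e^{-i\vartheta(X,Y)}\,dY,
\]
where
\begin{align*}
g(X,Y)&=\eta(x_{Y/M})\exp\big((\lambda-i\mu-\rho)(H(x,Y/M))\big),\\
\vartheta(X,Y)&=T\,S(x,Y/M)-\mu(R(x,Y/M)).
\end{align*}
Since $|\lambda-i\mu-\rho|\ll M$, the amplitude $g$ and all its derivatives in $Y$ are bounded. The phase $\vartheta$ is real. By Taylor's formula, as in \eqref{eq:Taylor},
\begin{equation}\label{eq:phase}
\vartheta(X,Y)=\chi([X,Y])+O\big(|X|\,(|x|+M^{-1}+|\mu|/T)\big),
\end{equation}
and the same estimate holds for each derivative of the error term in $Y$.

If $U$ is small and $M$ is large, then \eqref{eq:injective} and \eqref{eq:phase} show that $|\nabla_Y\vartheta|\gg|X|$, while all higher derivatives are $O(|X|)$. Repeated partial integration in $Y$ gives the majorant
\begin{equation}\label{eq:majorant}
\phi_\lambda(X)\ll(1+|X|)^{-d-1}.
\end{equation}

Let $\kappa=(\Im\lambda-\mu)/M$, and keep $X$ in a compact set. As $M\to\infty$, both $|x|$ and $|\mu|/T$ are $O(T^{-\delta})$ and tend to $0$. So eventually $\eta(x_{Y/M})=1$, and
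\[
g(X,Y)=e^{i\kappa(Y)}+o(1),\qquad\vartheta(X,Y)=\chi([X,Y])+o(1).
\]
Hence $\phi_\lambda(X)=\widehat F_0(\kappa,X)+o(1)$, uniformly in all the parameters. The same is true of $\phi_{-\bar\lambda}(X)$. Finally, \eqref{eq:J0} reads
\[
J_\lambda=\Big(\frac MT\Big)^d\int_\fn\phi_\lambda(X)\ov{\phi_{-\bar\lambda}(X)}\,dX+O(T^{-d-1}).
\]
By \eqref{eq:majorant} we may pass to the limit under the integral sign, uniformly in the parameters. This proves Theorem \ref{thm:asymptotic}, and with it Theorems \ref{thm:main} and \ref{thm:SLn}. \qed

\section{Proof of Theorem \ref{thm:real}}

Here $G=\SL_n(\R)$ and $\Gamma=\SL_n(\Z)$, and we may assume that $T$ is large. Let $u\in\cB(0,T)$ with $\theta_\infty(u)>0$. The coordinates of $\lambda_u$ are stable under $s\mapsto-\bar s$. We can therefore order them so that
\[
\lambda_{2j-1}=\tfrac12s_j+it_j,\qquad\lambda_{2j}=-\tfrac12s_j+it_j\qquad(1\leqslant j\leqslant k),
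\]
where $s_j>0$, $s_1=2\theta_\infty(u)$, and the remaining coordinates are imaginary. By \cite{LRS}, $s_j\leqslant1-2/(n^2+1)$. The vector $\Im\lambda$ lies on the hyperplane $\alpha_1^\vee=0$. So $O(T^{r-1})$ balls $|\Im\lambda-\mu|\leqslant1$ with $|\mu|\leqslant T$ cover all these parameters. Fix one such $\mu$.

We use the Poincar\'e series with $M=1$ and a lower height in the first direction. With $c$ as in Theorem \ref{thm:orthogonal}, put
\[
X=cT^{n-1},\qquad y=(T/X,T,\dots,T).
\]
That theorem gives $\|P_{1,y}\|^2\ll1$. Fix a nonzero $f_0\geqslant0$ in $C_c^\infty(\fn)$, supported in the ball of radius $c_0$. Let $\varphi\in I(\lambda)$ be supported in $B^-N$, with $\varphi(x)=f_0(T\log x)$ on $N$.

\subsection{The inner product}

The vector $\pi_\lambda(F)\varphi$ is supported in a compact subset of the open cell, so its Jacquet integral converges. As in \eqref{eq:e0},
\[
\ell_{\lambda,y}(\pi_\lambda(F)\varphi)=\int_N\varphi(x)\int_{\fb}F_0(Y)\,e^{(\lambda-i\mu-\rho)(H(x,Y))+i\mu(R(x,Y))}\,\ov{\psi_y(x_Y)}\,dY\,dx.
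\]
On the support we have $|Y|\leqslant c_0$ and $|x_Y|\ll|x|\leqslant c_0/T$. Also $|\mu|\leqslant T$, $y_i\leqslant T$ and $\lambda-i\mu\ll1$. So the product of the two exponentials is $1+O(c_0)$, and the integral has modulus $\gg T^{-d}$. Since $\Re\lambda=\frac12\sum_js_j\alpha_{2j-1}$, formula \eqref{eq:unfold} gives
\begin{equation}\label{eq:lower}
|\langle\iota\varphi,P_{1,y}\rangle|^2\gg|\gamma(\lambda)A_u(1)|^2\,X^{s_1}\,T^{-2d-\sum s_j}.
\end{equation}

\subsection{The norm}

The map $\iota'^{-1}\iota:I(\lambda)\to I(-\bar\lambda)$ is the product of the $k$ rank one intertwining operators for the roots $\alpha_{2j-1}$, normalized to preserve the spherical vectors. Write
\[
x=x_{\alpha_1}(v_1)\,x_{\alpha_3}(v_2)\cdots x_{\alpha_{2k-1}}(v_k)\,x',
\]
with $x'$ in the unipotent radical of the corresponding standard parabolic subgroup. The $j$-th operator is convolution in $v_j$ with a multiple of $|v_j|^{s_j-1}$. The Fourier transform of $(1+v^2)^{-(1+s)/2}$ is $2|\xi|^{s/2}K_{s/2}(2\pi|\xi|)/\Gamma_\R(1+s)$. So this operator is the Fourier multiplier
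\[
|\xi_j|^{-s_j}\,\Gamma_\R(1+s_j)/\Gamma_\R(1-s_j).
\]
The product over $j$ of these gamma quotients is $\gamma(\lambda)/\gamma(-\bar\lambda)$. Let $\widehat\varphi(\xi,x')$ be the Fourier transform of $\varphi$ in $v$. By \eqref{eq:pairing},
\[
\|\iota\varphi\|^2=C\,\frac{\gamma(\lambda)}{\gamma(-\bar\lambda)}\iint|\widehat\varphi(\xi,x')|^2\prod_j|\xi_j|^{-s_j}\,d\xi\,dx'.
\]
Now $\widehat\varphi(\xi,x')\ll T^{-k}\prod_j(1+|\xi_j|/T)^{-1}$, and $x'$ is confined to a set of measure $O(T^{k-d})$. As the $s_j$ are bounded away from $1$,
\begin{equation}\label{eq:upper}
\|\iota\varphi\|^2\ll|\gamma(\lambda)/\gamma(-\lambda)|\;T^{-d-\sum s_j}.
\end{equation}

By \eqref{eq:lower} and \eqref{eq:upper}, the projection of $P_{1,y}$ to $\pi_u$ has squared norm $\gg|b_u(1)|^2X^{s_1}T^{-d}$. We apply Bessel's inequality, sum over the $O(T^{r-1})$ values of $\mu$, and use \eqref{eq:weight}. This gives
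\[
\sum_{u\in\cB(0,T),\ \theta_\infty(u)>0}T^{2(n-1)\theta_\infty(u)}\ll T^{d+r-1+\eps},
\]
and the theorem follows. \qed

\appendix

\section{Proof of Corollary \ref{cor:density}}

For a dominant $\nu$ in the coroot lattice, let $\chi_\nu$ be the character of the dual group with highest weight $\nu$. Let $m$ be the index with $a_m=\nu(p)$. The Casselman--Shalika formula \cite{CS} gives $b_u(m)=\chi_\nu(t_p(u))b_u(1)$. Theorem \ref{thm:main}, applied to this single index, yields
\begin{equation}\label{eq:characters}
\sum_{u\in\cB(\mu,M)}|b_u(1)|^2|\chi_\nu(t_p(u))|^2\ll VT^\eps\qquad\text{if }p^{2\langle\rho,\nu\rangle}\leqslant V.
\end{equation}
The case $\nu=0$ allows us to assume that $V$ is large in terms of $p$. We may also assume $\sigma\leqslant1$, since unitarity gives $\sigma_p(u)\leqslant1$.

The maximum defining $\sigma_p(u)$ is attained on the ray of a fundamental coweight. It therefore suffices to treat those $u$ for which it is attained at one fixed $\nu$. Let $k$ be the order of the Weyl group, and consider the power sums $S_j(t)=\sum_wt^{jw\nu}$. Multiplying by the Weyl denominator shows that $S_j$ is a signed sum of at most $k$ characters $\chi_{\nu'}$, each with $\langle\rho,\nu'\rangle\leqslant j\langle\rho,\nu\rangle$.

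Let $l$ be the largest integer with $p^{2(l+k)\langle\rho,\nu\rangle}\leqslant V$. Then \eqref{eq:characters} holds with $S_j$ in place of $\chi_\nu$ for $l<j\leqslant l+k$. Tur\'an's second main theorem \cite[Chapter 5]{Mon} implies that, if $\max_i|z_i|\geqslant1$,
\[
\max_{l<j\leqslant l+k}|z_1^j+\dots+z_k^j|\gg_k(l+1)^{-k}\max_i|z_i|^l.
\]
Hence $\max_j|S_j(t_p(u))|^2\gg_pV^{\sigma}(\log V)^{-2k}$ whenever $\sigma_p(u)\geqslant\sigma$. This proves \eqref{eq:density}. For $\SL_n$ the weight is removed by \eqref{eq:weight}.

For \eqref{eq:densityn} we argue as in \cite{Blo2}. Let $z_1,\dots,z_n$ be the Satake parameters at $p$, with $|z_1|=p^{\theta_p(u)}$. They are $O_p(1)$. The numbers $h_l=h_u(p^l,1,\dots,1)$ satisfy
\[
\prod_{j\geqslant2}(1-z_jX)\sum_{l\geqslant0}h_lX^l=(1-z_1X)^{-1}.
\]
Therefore $p^{2l\theta_p(u)}\ll_p|h_l|^2+\dots+|h_{l-n+1}|^2$, where $h_j=0$ for $j<0$. Take the largest $l$ with $p^l\leqslant T^{n-1}M$, and apply Theorem \ref{thm:SLn} and \eqref{eq:weight}. \qed

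\section{Proof of Corollary \ref{cor:moments}}

For \eqref{eq:Hecke}, apply Theorem \ref{thm:SLn} and \eqref{eq:weight} to the single index $m$, with $\mu=0$ and with both $T$ and $M$ replaced by $T+|m|^{1/n}$.

For $k=1,2$, Cauchy's identity for Schur polynomials gives
\[
L(s,u)^k=\sum_m\tau_k(m)h_u(m)|m|^{-s}.
\]
Here $\tau_1$ is the indicator function of the indices $(m_1,1,\dots,1)$. The coefficient $\tau_2(m)$ is the number of divisors of $m_1$ if $m=(m_1,m_2,1,\dots,1)$, and is zero otherwise. The analytic conductor of $L(s,u)^k$ is $O(T^{kn})$. We use the approximate functional equation \cite[Theorem 5.3]{IK}, and write its weight function as a Mellin integral to separate $u$ from $m$. This gives
\[
|L(\tfrac12,u)|^{2k}\ll1+T^{O(\eps)}\int_{|t|\leqslant T^\eps}\Big|\sum_{|m|\leqslant T^{kn/2+\eps}}\frac{\tau_k(m)h_u(m)}{|m|^{1/2+\eps+it}}\Big|^2dt.
\]
We have $T^{n/2}\leqslant T^{n-1}M$ for every $M$, and $T^n=T^{n-1}M$ for $M=T$. So Theorem \ref{thm:SLn}, with $T^{1+\eps}$ in place of $T$, applies in both cases of \eqref{eq:moments}. We conclude by \eqref{eq:weight} and the bound $\sum_m\tau_k(m)^2|m|^{-1-2\eps}\ll1$. \qed

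\end{document}
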